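\documentclass[12pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}

\title[MF quotients and aspherical manifolds of finite K-area]{MF quotients, homological invariance, and aspherical manifolds of finite K-area}
\author{Claude}
\date{Autonomous unpublished manuscript}

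\begin{document}

\begin{abstract}
  Hunger proved that infinite K-area is a property of the image of the fundamental class in the homology of the fundamental group.
  We show that one may pass further, to the largest MF quotient of this group. If that quotient has a $\gamma$-element, the K-area
  is infinite precisely when the image is rationally non-zero. As an application, we construct closed aspherical manifolds of
  every dimension $n\geq 6$ over which all bundles of sufficiently small curvature are trivial. These manifolds and their finite
  covers have finite K-area. Rationally essential manifolds of finite K-area exist exactly in dimensions $n\geq 4$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Gromov \cite{Gro} introduced the K-area of a manifold to measure how flat a homologically non-trivial bundle over it can be.
Bundles of small curvature had earlier been used by Connes, Gromov and Moscovici \cite{CGM} to prove cases of the Novikov
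conjecture. We begin with the definition.

Let $M$ be a closed oriented Riemannian manifold of even dimension. It has \emph{infinite K-area} if for every $\epsilon>0$ there
is a Hermitian bundle of finite rank over $M$ which has a non-zero Chern number and a compatible connection with curvature
$\|\mathcal R^\nabla\|\leq\epsilon$ in the operator norm. Otherwise $M$ has \emph{finite K-area}. In odd dimensions these terms
refer to $M\times S^1$.

Following the work of Brunnbauer and Hanke \cite{BH} on enlargeability, Hunger \cite{Hun} defined infinite K-area for homology
classes of simplicial complexes. His main theorem says that a map which is an isomorphism on fundamental groups preserves this
property in both directions. Thus $M$ has infinite K-area if and only if the image of $[M]$ in $H_*(B\pi_1M;\Q)$ has. In
particular, this image must be non-zero, i.~e. $M$ must be \emph{(rationally) essential}.

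The converse is known for many groups. Gromov \cite{Gro} treated non-positively curved manifolds with residually finite
fundamental group. Kubota \cite{Kub} and Dadarlat \cite{Dad14,Dad21} proved that all rational K-theory classes of $B\Gamma$ are
almost flat over finite subcomplexes if $\Gamma$ is quasidiagonal and has a $\gamma$-element; see also \cite{CD,Wil}. Every group
which embeds coarsely in a Hilbert space has a $\gamma$-element \cite{Tu}. To our knowledge, no essential manifold of finite
K-area was known, let alone an aspherical one.

Our results are phrased in terms of the following quotient. An \emph{asymptotic homomorphism} of a countable group $\Gamma$ is a
sequence of maps $\phi_k\colon\Gamma\to U(d_k)$ with $\|\phi_k(gh)-\phi_k(g)\phi_k(h)\|\to 0$ for all $g,h\in\Gamma$. Put
\[
  \Rad\Gamma=\{g\in\Gamma:\|\phi_k(g)-1\|\to 0\text{ for every asymptotic homomorphism }(\phi_k)\}
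\]
and $\Gamma_\MF=\Gamma/\Rad\Gamma$. The group $\Gamma$ is \emph{MF} \cite{CDE} if $\Rad\Gamma=1$. Quasidiagonal groups are MF.
Groups which are not MF were found only in 2026; see Eckhardt \cite{Eck}, who also reports independent examples of S.~Sauer.

\begin{thm}\label{thm:invariance}
  Let $X$ be a connected simplicial complex with finitely generated fundamental group $\Gamma$, let $u\colon X\to B\Gamma_\MF$ be
  the canonical map, and let $\eta\in H_{2j}(X;R)$, where $j\geq 1$ and $R$ is an abelian group.
  \begin{enumerate}
    \item The class $\eta$ has infinite K-area if and only if $u_*\eta$ has. Hence infinite K-area is preserved in both
      directions by every map which induces an isomorphism on the MF quotients of the fundamental groups.
    \item Suppose that $R=\Q$ and that $\Gamma_\MF$ has a $\gamma$-element. Then $\eta$ has infinite K-area if and only if
      $u_*\eta\neq 0$.
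  \end{enumerate}
\end{thm}

Part (1) strengthens Hunger's theorem and is a short deduction from it. Part (2) replaces quasidiagonality in the result of Kubota
and Dadarlat by the MF property, and turns their sufficient condition into a criterion. Most of our work goes into showing how
much is lost in the passage from $\Gamma$ to $\Gamma_\MF$.

\begin{thm}\label{thm:aspherical}
  For every $n\geq 6$ there is a closed oriented smooth aspherical $n$-manifold $M$ such that $(\pi_1M)_\MF$ is a free group. For
  every Riemannian metric on $M$, the following holds.
  \begin{enumerate}
    \item For every finite connected cover $M'\to M$ there is $\delta>0$ such that all Hermitian bundles over $M'$ with a
      compatible connection satisfying $\|\mathcal R^\nabla\|\leq\delta$ are trivial. Moreover, $M'$ has finite K-area.
    \item For every $\epsilon>0$, the universal cover of $M$ has a smooth map of degree one to $S^n$ which is constant outside a
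      compact set and multiplies areas by at most $\epsilon$.
  \end{enumerate}
\end{thm}

For even $n$, part (2) implies that the universal cover has infinite K-area with compact supports. So infinite K-area does not
descend from the universal cover. Also, the Hilbert module bundles which Hanke and Schick \cite{HS07} associate to
area-enlargeable manifolds cannot in general be replaced by bundles of finite rank. For essential manifolds we obtain the exact
range of dimensions.

\begin{thm}\label{thm:essential}
  There is a closed oriented essential $n$-manifold of finite K-area if and only if $n\geq 4$.
\end{thm}

Two questions remain open. We do not know whether theorem \ref{thm:aspherical} holds for $n=4,5$; we reduce this to the existence
of a non-MF group with a finite two-dimensional classifying space. We also do not know whether the $\gamma$-element is needed in
theorem \ref{thm:invariance}. Removing it would, by \cite{CGM}, prove the Novikov conjecture in even degrees for all finitely
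generated MF groups.

The paper is organized as follows. In section \ref{sec:radical} we recall what we need from \cite{Hun} and prove theorem
\ref{thm:invariance}(1).

Section \ref{sec:detection} contains the proof of theorem \ref{thm:invariance}(2). We follow the KK-theoretic approach of Dadarlat
and Kubota. In place of their finite rank compressions we use strongly convergent asymptotic homomorphisms, as in Shulman's lifting
characterization of the MF property \cite{Shu}.

In section \ref{sec:group} we construct a non-MF group with a finite classifying space of dimension three. The obstruction to the
MF property is that of \cite{Eck}: one compares the Kazhdan projections of two nested conjugate subgroups, acting on matrices with
a rescaled Hilbert--Schmidt norm. A variant appears in \cite[appendix A]{FSS}. Our contribution is the small classifying space,
which is what gives the bound $n\geq 6$. The underlying Kazhdan group is built from graphs of Ollivier and Wise \cite{OW} in
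appendix \ref{app:kazhdan}.

Section \ref{sec:manifolds} is purely topological. Davis' reflection trick \cite{Dav83,Dav08} embeds a group with a finite
classifying space into the fundamental group of a closed aspherical manifold, but that group has a large Coxeter quotient, which
is MF. We modify the construction so that killing one prescribed element leaves only a free group (theorem \ref{thm:topological}).

Finally, section \ref{sec:finite} combines these results to prove theorems \ref{thm:aspherical} and \ref{thm:essential}.

\section{Almost flat bundles and the MF radical}

\label{sec:radical}

\subsection{Preliminaries}

All bundles are Hermitian and of finite rank. Results of \cite{Hun} are numbered as in the arXiv version of July 2016.

An \emph{$\epsilon$-flat bundle} over a simplicial complex is a bundle with isometric trivializations over the simplices whose
transition functions are $\epsilon$-Lipschitz. The trivializations over the edges define a unitary transport map $T_\ell$ along
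each simplicial path $\ell$.

Let $X$ be as in theorem \ref{thm:invariance}. Choose a finite connected subcomplex $S\subset X$ such that $\pi_1S\to\pi_1X$ is
onto and $\eta$ is the image of a class $\eta_S\in H_{2j}(S;R)$. Let $\Omega_{S\subset X}$ be the set of simplicial loops in $S$
which are null-homotopic in $X$. A bundle over $S$ \emph{detects} $\eta_S$ if its classifying map $S\to BU$ does not annihilate
$\eta_S$.

\begin{dfn}[{\cite[definition 7.1]{Hun}}]
  The class $\eta$ has \emph{infinite K-area} if there is a function $c\colon\Omega_{S\subset X}\to\R_{>0}$ such that for every
  $\epsilon>0$ some $\epsilon$-flat bundle over $S$ detects $\eta_S$ and satisfies $\|T_\ell-\id\|\leq c(\ell)\epsilon$ for all
  $\ell\in\Omega_{S\subset X}$.
\end{dfn}

This does not depend on $S$ and $\eta_S$. In particular, the zero class does not have infinite K-area. We use the following results
of \cite{Hun}, in which no constant depends on the rank of the bundles.

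\begin{itemize}
  \item[(H1)] If $\ell$ is null-homotopic in the base of an $\epsilon$-flat bundle, then $\|T_\ell-\id\|\leq c(\ell)\epsilon$ for
    $\epsilon\leq\delta(\ell)$ (theorem 3.4).
  \item[(H2)] Let $f\colon X\to Y$ be a map. If $f_*\eta$ has infinite K-area, so has $\eta$. The converse holds if $f$ is an
    isomorphism on fundamental groups (theorem 7.2).
  \item[(H3)] For a finite complex and finitely many loops generating its fundamental group, there is $\delta>0$ such that two
    $\delta$-flat bundles whose transport maps along these loops are $\delta$-close are isomorphic (theorem 8.8).
  \item[(H4)] Over a closed triangulated Riemannian manifold $M$, a bundle with $\|\mathcal R^\nabla\|\leq\epsilon$ is
    $c(M)\epsilon$-flat. If $M$ is oriented and of even dimension, it has infinite K-area if and only if $[M]\in H_*(M;\Q)$ has
    (theorems 2.6 and 7.3).
\end{itemize}

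Call a sequence of $\epsilon_k$-flat bundles $E_k\to S$ \emph{asymptotically flat in $X$} if $\epsilon_k\to 0$ and
$\|T_\ell^{E_k}-\id\|\to 0$ for each $\ell\in\Omega_{S\subset X}$.

\begin{lem}\label{lem:sequences}
  The class $\eta$ has infinite K-area if and only if there is a sequence of bundles which is asymptotically flat in $X$ and all
  of whose members detect $\eta_S$.
\end{lem}
\begin{proof}
  Only sufficiency needs an argument. Write $\Omega_{S\subset X}=\{\ell_1,\ell_2,\ldots\}$. After passing to a subsequence, $E_k$
  is $2^{-k}$-flat and $\|T_{\ell_i}^{E_k}-\id\|\leq 2^{-k}$ for $i\leq k$. For $i>k$ this norm is at most $2\leq 2^i2^{-k}$. So we
  may take $c(\ell_i)=2^i$.
\end{proof}

Given such a sequence, represent each $g\in\pi_1X$ by a based simplicial loop $\ell_g$ in $S$ and put
$\phi_k(g)=(T_{\ell_g}^{E_k})^{-1}$. The loops $\ell_g*\ell_h*\bar\ell_{gh}$ belong to $\Omega_{S\subset X}$, so $(\phi_k)$ is an
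asymptotic homomorphism of $\pi_1X$, which we call the \emph{holonomy}. For the same reason, changing $\ell_g$ changes $\phi_k(g)$
by a sequence tending to zero.

\begin{lem}\label{lem:radical}
  The subgroup $\Rad\Gamma$ is normal, $\Gamma_\MF$ is MF, and every homomorphism $\Gamma\to\Lambda$ maps $\Rad\Gamma$ into
  $\Rad\Lambda$. Residually finite groups are MF. If $\Gamma'\subset\Gamma$ has finite index, then $\Rad\Gamma'=\Rad\Gamma$.
\end{lem}
\begin{proof}
  Asymptotic homomorphisms are the lifts of homomorphisms into the unitary groups of the algebras $\prod M_{d_k}/\bigoplus
  M_{d_k}$, and $\Rad\Gamma$ is the intersection of their kernels. This gives the first three assertions. Permutation
  representations show that $\Rad\Gamma$ lies in every subgroup $\Gamma'$ of finite index. Finally, an asymptotic homomorphism
  $(\phi_k)$ of $\Gamma'$ induces one of $\Gamma$ by the usual formula with coset representatives. For $g\in\Gamma'$, one diagonal
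  block of the induced matrix is $\phi_k(g)$. Hence $\Rad\Gamma\subset\Rad\Gamma'$.
\end{proof}

\subsection{Passing to the MF quotient}

\begin{proof}[Proof of theorem \ref{thm:invariance}(1)]
  If $u_*\eta$ has infinite K-area, so has $\eta$ by (H2). Conversely, let $(E_k)$ be as in lemma \ref{lem:sequences}. Attach
  triangulated disks to $X$ along loops representing the elements of $\Rad\Gamma$. This gives a complex $X'\supset X$, and $u$
  extends to a map $X'\to B\Gamma_\MF$ which is an isomorphism on fundamental groups.

  A loop $\ell\in\Omega_{S\subset X'}$, joined to the base point by a path in $S$, represents an element of $\Rad\Gamma$. Applying
  the definition of the radical to the holonomy, we get $\|T_\ell^{E_k}-\id\|\to 0$. So $(E_k)$ is asymptotically flat in $X'$,
  and the image of $\eta$ in $X'$ has infinite K-area. By (H2), so has $u_*\eta$. The last sentence of (1) follows by applying
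  this to the source and the target of the map.
\end{proof}

\begin{prop}\label{prop:trivial}
  Let $X$ be a finite connected complex such that $(\pi_1X)_\MF$ is free. Then there is $\delta>0$ such that every $\delta$-flat
  bundle over $X$ is trivial.
\end{prop}
\begin{proof}
  Otherwise there are non-trivial $\frac 1k$-flat bundles $E_k\to X$. By (H1) they are asymptotically flat in $X$. Let $(\phi_k)$
  be their holonomy. Choose $g_1,\ldots,g_r\in\Gamma=\pi_1X$ lifting a basis of $\Gamma_\MF$, and let $\psi_k$ be the
  representation of $\Gamma$ which factors through $\Gamma_\MF$ and satisfies $\psi_k(g_i)=\phi_k(g_i)$. Every $g\in\Gamma$ is the
  product of a word in the $g_i$ and an element of $\Rad\Gamma$, so $\|\phi_k(g)-\psi_k(g)\|\to 0$. By (H3), for large $k$ the
  bundle $E_k$ is isomorphic to the flat bundle defined by $\psi_k$. This is the pullback of a complex vector bundle over a wedge
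  of circles, hence trivial, a contradiction.
\end{proof}

\section{Classes of infinite K-area}

\label{sec:detection}

Let $\Lambda$ be a countable group and $u\colon S\to B\Lambda$ a map from a finite connected complex with vertex set $V$.

\subsection{Bundles associated to asymptotic homomorphisms}

Describe $u$ by elements $g_{vw}\in\Lambda$, defined whenever $v$ and $w$ lie in a common simplex, with $g_{vw}g_{wx}=g_{vx}$ on
every simplex. Let $x_v$ be the barycentric coordinates and put $a_v=x_v/(\sum_wx_w^2)^{1/2}$. Then
\[
  e=(a_va_wg_{vw})_{v,w\in V}\in M_V(C(S)\otimes\C\Lambda)
\]
is a projection, which represents the Mishchenko bundle. Given an asymptotic homomorphism $(\phi_k)$ of $\Lambda$, apply $\phi_k$
to the entries of $e$. Let $q_k$ be the spectral projection of the Hermitian part of $\phi_k(e)$ for the interval
$(\frac 12,\infty)$. For large $k$, its range is a bundle $E(\phi_k)\to S$. The next lemma is a form of the correspondence in
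\cite{CGM,CD}.

\begin{lem}\label{lem:bundles}
  The bundles $E(\phi_k)$ have $\epsilon_k$-flat structures with $\epsilon_k\to 0$ such that
  $\|T_\ell-\phi_k(u_*[\ell])^{-1}\|\to 0$ for every simplicial loop $\ell$.
\end{lem}
\begin{proof}
  For sequences of matrix-valued functions on a simplex, write $A_k\approx B_k$ if the supremum norm and the Lipschitz constant of
  $A_k-B_k$ tend to zero. The sum of these two quantities is a submultiplicative norm.

  Choose a vertex $w(\sigma)$ in each simplex $\sigma$. Over $|\sigma|$, the column
  $J_\sigma=(a_v\phi_k(g_{vw(\sigma)}))_{v\in\sigma}$ is an isometry $\C^{d_k}\to(\C^{d_k})^V$ whose Lipschitz constant is bounded
  independently of $k$, and $\phi_k(e)\approx J_\sigma J_\sigma^*$. As $J_\sigma J_\sigma^*$ is a projection, the Cauchy integral
  formula gives $q_k\approx J_\sigma J_\sigma^*$. Hence
  \[
    \Phi_\sigma=q_kJ_\sigma(J_\sigma^*q_kJ_\sigma)^{-1/2}\approx J_\sigma
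  \]
  is an isometric trivialization of $E(\phi_k)$ over $|\sigma|$ for large $k$. For $\rho\subset\sigma$, the transition function
  satisfies $\Phi_\rho^*\Phi_\sigma\approx\phi_k(g_{w(\rho)w(\sigma)})$, and the right hand side is constant. So the Lipschitz
  constants tend to zero. It also follows that, in the trivializations over the vertices, transport along an edge from $v$ to $w$
  is asymptotic to $\phi_k(g_{wv})$. Multiplying along $\ell$ completes the proof.
\end{proof}

In particular, the radical is the largest subgroup for which the proof of theorem \ref{thm:invariance}(1) works: outside it,
transport need not tend to the identity.

\subsection{Approximation of Fredholm representations}

Let $\pi$ be the sum of countably infinitely many copies of the regular representation of $\Lambda$ and of the trivial
representation. Denote its Hilbert space, with the standard orthonormal basis, by $\cH$.

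\begin{lem}\label{lem:strong}
  If $\Lambda$ is MF, there are finite rank projections $P_k$ on $\cH$ and an asymptotic homomorphism
  $\phi_k\colon\Lambda\to U(P_k\cH)$ such that each basis vector lies in $P_k\cH$ for large $k$, and $\phi_k(g)P_k\to\pi(g)$
  strongly for all $g$.
\end{lem}
\begin{proof}
  For $g\neq 1$ there are $c>0$ and an asymptotic homomorphism $(\psi_k)$ such that each $\psi_k(g)$ has an eigenvalue $\zeta_k$
  with $|\zeta_k-1|\geq c$. In $\psi_k\oplus 1$, the normalized sum $\xi_k$ of a unit eigenvector and a unit vector of the trivial
  summand satisfies
  \[
    |\langle(\psi_k\oplus 1)(g)\xi_k,\xi_k\rangle|=\tfrac 12|1+\zeta_k|\leq(1-c^2/4)^{1/2}<1.
  \]
  A tensor product of a fixed finite number of asymptotic homomorphisms is again one. So, given a finite set $F\subset\Lambda$, we
  can find a map $\phi\colon\Lambda\to U(d)$, as nearly multiplicative on $F\cup F^{-1}$ as we like, and a unit vector $\xi$ such
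  that the vectors $\phi(g)\xi$, $g\in F$, are as nearly orthonormal as we like.

  Let $F_1\subset F_2\subset\cdots$ be finite sets exhausting $\Lambda$. Orthonormalizing, we get for each $k$ a map $\phi$ which
  is multiplicative up to $\frac 1k$ on $F_k$, and an orthonormal family $(\xi_g)_{g\in F_k}$ with
  $\|\phi(h)\xi_g-\xi_{hg}\|\leq\frac 1k$ whenever $g,h,hg\in F_k$. Let $\phi_k$ be the sum of $k$ copies of $\phi$ and $k$ trivial
  representations. Embed its space isometrically in $\cH$, sending $\xi_g$ in the $i$-th copy to $\delta_g$ in the $i$-th copy of
  $\ell^2\Lambda$, and the trivial summands to the first $k$ trivial summands of $\pi$.
\end{proof}

Let $\cK$ be the compact operators on $\cH$ and $\cU$ the universal UHF algebra, so that
$K_0(C(S)\otimes\cK\otimes\cU)=K^0(S)\otimes\Q$. An element of $KK(A,\cU)$ is represented by a pair of $*$-homomorphisms
$\rho_\pm\colon A\to M(\cK\otimes\cU)$ which agree modulo $\cK\otimes\cU$. Kasparov's dual assembly map, followed by the Chern
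character, is a map
\[
  \nu\colon KK(C^*\Lambda,\cU)\to\prod_jH^{2j}(B\Lambda;\Q)\quad\text{with}\quad
  u^*\nu[\rho_+,\rho_-]=\ch\bigl([\rho_+(e)]-[\rho_-(e)]\bigr).
\]
We need two known facts.
\begin{itemize}
  \item[(K1)] If $\Lambda$ has a $\gamma$-element, then the restriction of $\nu$ to the image of $KK(C_r^*\Lambda,\cU)$ is
    surjective. See \cite[section 4]{Dad21}, which builds on \cite{Kas88,Kub}.
  \item[(K2)] Let $A$ be separable and unital, and let $\pi_0\colon A\to B(\cH)\subset M(\cK\otimes\cU)$ be faithful and unital
    with $\pi_0(A)\cap\cK=0$. For every unital $*$-homomorphism $\rho\colon A\to M(\cK\otimes\cU)$, the sum $\rho\oplus\pi_0$ is
    unitarily equivalent to $\pi_0$ modulo $\cK\otimes\cU$. This is Kasparov's absorption theorem \cite{Kas80} for the nuclear
    algebra $\cU$.
\end{itemize}

\begin{proof}[Proof of theorem \ref{thm:invariance}(2)]
  If $u_*\eta=0$, then $\eta$ does not have infinite K-area by part (1). So let $u_*\eta\neq 0$, put $\Lambda=\Gamma_\MF$, and
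  restrict $u$ to a subcomplex $S$ as in section \ref{sec:radical}.

  By (K1) there is $x=[\rho_+,\rho_-]\in KK(C_r^*\Lambda,\cU)$ with $\langle u^*\nu(x),\eta_S\rangle\neq 0$. Let $\pi_0$ be the
  representation of $C_r^*\Lambda$ on $\cH$ which equals $\pi$ on the regular summands and zero on the others. Applying (K2) to
  the unitization of $C_r^*\Lambda$, we may assume that both $\rho_+$ and $\rho_-$ agree with $\pi_0$ modulo $\cK\otimes\cU$. Then
  $x=[\rho_+,\pi_0]-[\rho_-,\pi_0]$, and one of these two classes, say $[\rho_0,\pi_0]$, pairs non-trivially with $\eta_S$.

  Put $\rho(g)=\rho_0(g)+1-\rho_0(1)$. This is a unitary representation of $\Lambda$ which agrees with $\pi$ modulo
  $\cK\otimes\cU$. The pair $(\rho,\pi)$ differs from $(\rho_0,\pi_0)$ by a pair factoring through the trivial character, which
  contributes only in degree zero. Hence
  \[
    y=[\rho(e)]-[\pi(e)]\in K^0(S)\otimes\Q\quad\text{satisfies}\quad\langle\ch y,\eta_S\rangle\neq 0.
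  \]
  By definition, $y$ is the class of $[(e,\rho(e))]-[(e,\pi(e))]\in K_0(C(S)\otimes D)$ in the K-theory of the ideal, where
  \[
    D=\{(a,\pi(a)+b):a\in C^*\Lambda,\ b\in\cK\otimes\cU\}
  \]
  is a split extension of $C^*\Lambda$ by $\cK\otimes\cU$.

  Take $P_k$ and $\phi_k$ from lemma \ref{lem:strong}, and put $B_k=B(P_k\cH)\otimes\cU$ and $B_\infty=\prod B_k/\bigoplus B_k$.
  The sequence $(\phi_k\otimes 1)$ defines a $*$-homomorphism $\phi\colon C^*\Lambda\to B_\infty$, and $\kappa(b)=(P_kbP_k)_k$
  defines a $*$-homomorphism $\kappa\colon\cK\otimes\cU\to B_\infty$. Strong convergence gives $\phi(a)\kappa(b)=\kappa(\pi(a)b)$.
  Therefore
  \[
    \Phi\colon D\to B_\infty,\quad(a,\pi(a)+b)\mapsto\phi(a)+\kappa(b)
  \]
  is a unital $*$-homomorphism. Lift the unitaries $\Phi(g,\rho(g))$ to unitaries in the $B_k$, and approximate these by unitaries
  over unital matrix subalgebras $M_{m_k}\subset\cU$. We obtain an asymptotic homomorphism
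  $\psi_k\colon\Lambda\to U(P_k\cH\otimes\C^{m_k})$ which represents $g\mapsto\Phi(g,\rho(g))$.

  Lifting projections defines a homomorphism from $K_0(C(S)\otimes B_\infty)$ to the group of sequences in $K^0(S)\otimes\Q$
  modulo the eventually vanishing ones. It sends $\kappa_*y$ to the constant sequence $y$. Indeed, $y$ is a difference of
  projections over $C(S)\otimes P\cK P\otimes\cU$ for a projection $P$ onto finitely many basis vectors, and $P\leq P_k$ for large
  $k$. Since $\kappa_*y=\Phi_*[(e,\rho(e))]-\Phi_*[(e,\pi(e))]$, we conclude that
  \[
    y=\tfrac 1{m_k}[E(\psi_k)]-[E(\phi_k)]\quad\text{for large }k.
  \]
  So for each large $k$, one of $E(\psi_k)$ and $E(\phi_k)$ detects $\eta_S$. Both sequences are asymptotically flat in $X$ by
  lemma \ref{lem:bundles}. Now lemma \ref{lem:sequences} applies.
\end{proof}

\section{A three-dimensional group which is not MF}

\label{sec:group}

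The goal of this section is the following result. We write $\ncl{w}$ for the normal closure of $w$.

\begin{thm}\label{thm:group}
  There are a group $G$ with a finite classifying space of dimension three and an element $w\neq 1$ of $\Rad G$ such that
  $G/\ncl{w}$ is free.
\end{thm}

We start from an infinite complex, whose construction is postponed to appendix \ref{app:kazhdan}.

\begin{prop}\label{prop:kazhdan}
  There are an aspherical $2$-complex $Y$, whose $1$-skeleton is a wedge of two circles $a$ and $b$, and a cellular map
  $f\colon Y\to Y$ with the following properties.
  \begin{enumerate}
    \item The $2$-cells of $Y$ are $d_{i,c}$, where $i\geq 0$ and $c$ runs through a finite set. The characteristic map of
      $d_{i+1,c}$ is the composition of that of $d_{i,c}$ with $f$.
    \item The group $H=\pi_1Y$ has property (T), and $a,b\neq 1$ in $H$.
    \item The endomorphism $\theta=f_*$ of $H$ is injective and not surjective.
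  \end{enumerate}
\end{prop}

\subsection{The classifying space}

Consider the group
\[
  G_0=\bigl\langle\,H\times\langle z\rangle,\ t\ \big|\ tht^{-1}=\theta(h)\ (h\in H),\quad tz^2t^{-1}=z\,\bigr\rangle,
\]
where $z$ has infinite order. It is the HNN extension of $H\times\langle z\rangle$ along an isomorphism
$H\times\langle z^2\rangle\to\theta(H)\times\langle z\rangle$. Choose $x\in H\setminus\theta(H)$ and put
\[
  y=t^{-1}xt,\qquad w=zyz^{-1}y^{-1}=z\,t^{-1}xt\,z^{-1}\,t^{-1}x^{-1}t.
\]
As $x\notin\theta(H)\times\langle z\rangle$ and $z\notin H\times\langle z^2\rangle$, Britton's lemma shows that $w\neq 1$.

\begin{lem}\label{lem:finite}
  The group $G_0$ has a finite classifying space of dimension three.
\end{lem}
\begin{proof}
  Let $Z$ be obtained from $Y\times S^1$ by attaching $Y\times S^1\times[0,1]$. At $0$ we use the product of $\id_Y$ with the
  double cover of $S^1$, and at $1$ we use $f\times\id$. Both maps are $\pi_1$-injective, so $Z$ is aspherical with fundamental
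  group $G_0$.

  Let $Y_j$ be the union of the $1$-skeleton $Y_{-1}$ and the cells $d_{i,c}$ with $i\leq j$. The subspaces
  \[
    Z_j=(Y_j\times S^1)\cup(Y_{j-1}\times S^1\times[0,1]),\qquad j\geq 0,
  \]
  exhaust $Z$, and $Z_0$ is a finite $3$-complex. The difference $Z_{j+1}\setminus Z_j$ consists of the products
  $d_{j,c}\times S^1\times(0,1)$ and $d_{j+1,c}\times S^1$ of open cells. By proposition \ref{prop:kazhdan}(1), the second product
  is the face at $1$ of the first. So $Z_{j+1}$ arises from $Z_j$ by attaching copies of $D^2\times[0,1]\times S^1$ along
  \[
    \bigl((\partial D^2\times[0,1])\cup(D^2\times\{0\})\bigr)\times S^1,
  \]
  which is a deformation retract. Hence all the inclusions $Z_j\subset Z_{j+1}$ are homotopy equivalences, and $Z\simeq Z_0$.
\end{proof}

In particular, $G_0$ is torsion-free. Let $G$ be obtained from $G_0$ by adjoining four stable letters which conjugate $w$ to $a$,
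$b$, $z$ and $t$, respectively. This is an HNN extension along infinite cyclic groups. So $G$ contains $G_0$, and attaching four
cylinders to $Z_0$ gives a finite classifying space of dimension three. The quotient $G/\ncl{w}$ is free on the new stable letters.

\subsection{The radical}

Let $p\in C^*H\subset C^*G$ be the Kazhdan projection. In every unitary representation it is the projection onto the $H$-fixed
vectors. By property (T), the element $\Delta=(a-1)^*(a-1)+(b-1)^*(b-1)$ has a spectral gap at $0$. Hence
\begin{equation}\label{eq:kazhdan}
  a-1=(a-1)(1-p),\qquad 1-p\in(C^*H)\cdot\Delta.
\end{equation}

\begin{proof}[Proof of theorem \ref{thm:group}]
  It remains to show that $w\in\Rad G$. Otherwise there are $c>0$ and an asymptotic homomorphism $(\phi_k)$ with
  $\|\phi_k(w)-1\|\geq c$ for all $k$. It defines a $*$-homomorphism $\phi$ from $C^*G$ to
  $\mathcal A=\prod M_{d_k}/\bigoplus M_{d_k}$. Lift $\phi(1-p)$ to a sequence of projections, and let $r_k$ be their ranks. Since
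  $a$ is conjugate to $w$, the first formula in \eqref{eq:kazhdan} shows that $r_k\geq 1$ for large $k$. We discard the other $k$.

  Let $\cH_k$ be $M_{d_k}$ with the inner product $\Tr(\xi^*\xi')/r_k$, and let $\cH_\omega$ be the ultraproduct of these Hilbert
  spaces along a free ultrafilter. Let $J\subset\mathcal A$ be the set of elements which have a bounded lift $(\xi_k)$ with
  $\rk\xi_k=O(r_k)$. This is a two-sided ideal, not necessarily closed. We have
  \[
    \|\xi_k\|_{\cH_k}^2\leq\|\xi_k\|^2\rk(\xi_k)/r_k.
  \]
  So such a lift of $\xi\in J$ defines a vector $[\xi]\in\cH_\omega$, which does not depend on the lift. The set
  $J_0=\{\xi\in J:[\xi]=0\}$ is again a two-sided ideal of $\mathcal A$. Note that $\phi(1-p)\in J$ defines a unit vector.

  Conjugation by $\phi_k(g)$ is a unitary operator on $\cH_k$, and these operators are asymptotically multiplicative in the
  operator norm. We obtain a $*$-homomorphism $\sigma$ from $C^*G$ to $\mathcal B=\prod B(\cH_k)/\bigoplus B(\cH_k)$. The algebra
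  $\mathcal B$ acts on $\cH_\omega$, and $\sigma(g)[\xi]=[\phi(g)\xi\phi(g)^*]$ for $\xi\in J$.

  The group $t^{-1}Ht$ contains $H$, so its Kazhdan projection satisfies $t^{-1}pt\leq p$. In the finite C*-algebra $\mathcal B$, a
  projection is not equivalent to a proper subprojection. Thus $\sigma(t^{-1}pt)=\sigma(p)$. This means that every $H$-fixed
  vector of $\cH_\omega$ is fixed by $t^{-1}Ht$, and in particular by $y$.

  By \eqref{eq:kazhdan}, $\phi(a)-1\in J$. Since $z$ is conjugate to $a$, also $\phi(z)-1\in J$. The vector $[\phi(z)-1]$ is fixed
  by $H$ because $z$ commutes with $H$. Hence it is fixed by $y$, which says that $\phi(yzy^{-1})-\phi(z)\in J_0$. It follows that
  $\phi(w)-1\in J_0$, and by conjugation $\phi(a)-1$ and $\phi(b)-1$ lie in $J_0$. Now the second formula in \eqref{eq:kazhdan}
  gives $\phi(1-p)\in J_0$. This is impossible, since $[\phi(1-p)]$ is a unit vector.
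\end{proof}

\section{Aspherical manifolds}

\label{sec:manifolds}

In this section we prove the following statement, which does not involve the MF property.

\begin{thm}\label{thm:topological}
  Let $G$ be a group with a finite classifying space of dimension $d$, let $g\neq 1$ be an element of $G$, and let
  $n\geq\max(2d,4)$. Then there are a closed oriented smooth aspherical $n$-manifold $M$ and an embedding $G\subset\pi_1M$ such
  that $\pi_1M/\ncl{g}$ is free. Moreover, $M$ contains a two-sided $\pi_1$-injective torus $T^{n-1}$.
\end{thm}

We first construct a manifold with boundary by reflections. Then we join its boundary components in pairs by drilled cylinders,
until only tori remain. Finally we close up these tori in such a way that killing $g$ kills all of them.

\subsection{Blocks and drilled cylinders}

A \emph{block} is a compact connected oriented smooth aspherical $n$-manifold whose boundary components are aspherical and
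$\pi_1$-injective. Suppose that finitely many blocks are glued along pairs of boundary components by orientation-reversing
diffeomorphisms, and that the result is connected. By the theory of graphs of spaces, it is again a block, and the pieces are
$\pi_1$-injective in it.

By a \emph{wall} in a closed connected orientable aspherical manifold we mean a closed connected two-sided smooth hypersurface
which is aspherical and $\pi_1$-injective.

\begin{lem}\label{lem:drilling}
  Let $\Sigma_1,\ldots,\Sigma_k$ be walls in a closed connected oriented aspherical $(n-1)$-manifold $N$. They may intersect or
  coincide. Let $C$ be obtained from $N\times[0,1]$ by removing thin open tubular neighborhoods of $\Sigma_i\times\{t_i\}$, where
  $0<t_1<\cdots<t_k<1$. Then $C$ is a block. Its boundary consists of two \emph{ends}, which are copies of $N$, and of the
  \emph{inner components} $\Sigma_i\times S^1$. If the groups $\pi_1\Sigma_i$ normally generate $\pi_1N$, then the groups of the
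  inner components normally generate $\pi_1C$.
\end{lem}
\begin{proof}
  Since $C$ is glued from $k$ manifolds of the same kind with one wall each, we may assume $k=1$ for the first assertion. Let $N'$
  be the complement of a collar $\Sigma\times(-1,1)$ in $N$. The components of $N'$ are aspherical and $\pi_1$-injective in $N$.
  Indeed, their preimages in the contractible universal cover of $N$ are cut out by contractible hypersurfaces, so they are
  contractible by the theorems of van Kampen and Mayer--Vietoris. Now
  \[
    C=(N'\times[0,1])\cup\bigl(\Sigma\times[-1,1]\times([0,\tfrac 13]\cup[\tfrac 23,1])\bigr)
  \]
  is a graph of aspherical spaces with two $\pi_1$-injective edge spaces $\Sigma$. Hence $C$ is aspherical.

  The projection $C\to N$ shows that the ends are $\pi_1$-injective. On $\pi_1(\Sigma\times S^1)$, this projection is injective on
  $\pi_1\Sigma$ and kills the meridian $S^1$. The projection of $C$ to the underlying graph maps the meridian to the circuit
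  formed by the two edges, which has infinite order. So $\Sigma\times S^1$ is $\pi_1$-injective.

  For general $k$, filling the tubes back in kills the meridians and gives $N\times[0,1]$. So the quotient of $\pi_1C$ by the
  groups of the inner components is the quotient of $\pi_1N$ by the groups $\pi_1\Sigma_i$.
\end{proof}

\begin{dfn}
  Let $\mathcal C_0$ be the class of tori of positive dimension. A closed connected orientable aspherical manifold belongs to
  $\mathcal C_{h+1}$ if it belongs to $\mathcal C_h$, or if its fundamental group is normally generated by those of a non-empty
  finite family of walls which belong to $\mathcal C_h$.
\end{dfn}

If $N\in\mathcal C_h$, then $N\times S^1\in\mathcal C_h$. This follows by induction on $h$, using the walls $\Sigma\times S^1$.

\subsection{Reflections}

We use the following facts about Davis' construction; see \cite{Dav83} and \cite[chapters 8--11]{Dav08}. Let $Q$ be a compact
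orientable aspherical smooth manifold with corners. Suppose that some of its facets $B_\sigma$ are declared to be mirrors, that a
family of mirrors intersects whenever they intersect pairwise, and that the mirrors and their non-empty intersections are disks.
Color the mirrors with $m$ colors so that intersecting mirrors have different colors.

Let $\Pi$ be the right-angled Coxeter group with one generator $s_\sigma$ for each mirror, two generators commuting if the mirrors
intersect. Let $\Pi^0$ be the kernel of the coloring homomorphism $\Pi\to(\Z/2)^m$. Glue copies of $Q$, called chambers and
indexed by $\Pi$, along their mirrors. The result $\widehat A$ is built by attaching one chamber at a time along a disk. So it is
aspherical, and $\pi_1\widehat A$ is the free product of the groups of the chambers. The group $\Pi^0$ acts freely and preserves
the orientation. Thus $A(Q)=\widehat A/\Pi^0$ is a compact orientable smooth aspherical manifold, and there is an exact sequence
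\begin{equation}\label{eq:reflection}
  1\to\pi_1\widehat A\to\pi_1A(Q)\to\Pi^0\to 1.
\end{equation}

The first example is the $m$-dimensional permutohedron, with any smooth structure as a manifold with corners. Its facets
$B_\sigma$ are indexed by the non-empty proper subsets $\sigma$ of a set with $m+1$ elements, and two facets intersect if the
subsets are nested. Take all facets as mirrors and color them by cardinality. We call the closed manifold $A(Q)$ a \emph{Tomei
manifold}, after \cite{Tom}. Its fundamental group is $\Pi^0$.

\begin{lem}\label{lem:tomei}
  A Tomei manifold of dimension $m\geq 1$ belongs to $\mathcal C_{m-1}$.
\end{lem}
\begin{proof}
  For $m=1$ it is a circle. Let $m\geq 2$, and let $\sigma$ have $1$ or $m$ elements. Then $B_\sigma$ is a permutohedron of
  dimension $m-1$, and all the other colors occur on its facets. The copies of $B_\sigma$ therefore form a Tomei manifold
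  $\Sigma_\sigma$ of dimension $m-1$. It is two-sided, as it separates chambers which differ in the coordinate of the color of
  $\sigma$. Its fundamental group maps isomorphically onto $\Pi^0\cap\Pi_\sigma$, where $\Pi_\sigma$ is generated by the $s_\tau$
  with $\tau\subsetneq\sigma$ or $\tau\supsetneq\sigma$. So $\Sigma_\sigma$ is a wall.

  The group $\langle s_\sigma,\Pi_\sigma\rangle$ normalizes $\Pi^0\cap\Pi_\sigma$ and maps onto $\Pi/\Pi^0$. Hence the normal
  closure $K$ of all these subgroups in $\Pi^0$ is normal in $\Pi$. Let $\tau$ and $\tau'$ be subsets with $j$ elements which
  differ by exchanging one element. If $j<m$, they lie in a common subset with $m$ elements. If $j=m$, they contain a common
  singleton. In both cases $s_\tau s_{\tau'}\in K$. So the image of $s_\tau$ in $\Pi/K$ depends only on the color of $\tau$. These
  $m$ images commute, as one sees from a maximal chain of subsets. Hence $|\Pi/K|\leq 2^m$ and $K=\Pi^0$. The lemma follows by
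  induction.
\end{proof}

The coloring by dimension in the next proof is the one behind Gromov's ``product with interval'' hyperbolization, see \cite{DJ}.

\begin{prop}\label{prop:block}
  In the situation of theorem \ref{thm:topological}, there is a block $A$ with $G\subset\pi_1A$ such that:
  \begin{enumerate}
    \item every boundary component of $A$ is a torus or a Tomei manifold,
    \item $\pi_1A$ is normally generated by the groups of the boundary components, and
    \item a coordinate circle in one of the boundary tori is freely homotopic to $g$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Since $n\geq 2d$, the classifying space of $G$ has a stably parallelizable $n$-dimensional thickening $W$, with one $k$-handle
  for each $k$-cell \cite{Wall}. Indeed, the attaching spheres can be embedded by general position. Their normal bundles are
  stably trivial and of rank $n-k>k-1$, so they have framings which preserve stable parallelizability. As $n-d\geq 2$, the
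  boundary $\partial W$ is connected and $\pi_1\partial W\to G$ is onto.

  Choose non-trivial generators $g_0=g,g_1,\ldots,g_r$ of $G$. They have infinite order. Represent them by disjoint embedded
  circles in $\partial W$. For each $i$, take a copy of $T^{n-1}\times[0,1]$. Identify a tubular neighborhood $S^1\times D^{n-2}$ of
  a coordinate circle in $T^{n-1}\times\{0\}$ with one of the $i$-th circle in $\partial W$, and smooth the corners. The resulting
  manifold $Q$ is orientable and aspherical, and $\pi_1Q$ is an amalgam of $G$ with copies of $\Z^{n-1}$ along infinite cyclic
  groups. Its boundary consists of the $\pi_1$-injective tori $T^{n-1}\times\{1\}$, whose groups normally generate $\pi_1Q$, and of
  one further component $L$.

  Triangulate $L$ smoothly. For each simplex $\sigma$, let $B_\sigma\subset L$ be the cell dual to the vertex $\sigma$ of the
  barycentric subdivision. These cells make $Q$ a smooth manifold with corners \cite[section 17]{Dav83}, and a family of them
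  intersects if and only if the simplices form a chain. Take the $B_\tau$ with $\dim\tau\leq n-2$ as mirrors, color them by
  dimension, and put $A=A(Q)$.

  The boundary of $A$ consists of copies of the above tori and of one component $N_\sigma$ for each simplex $\sigma$ of dimension
  $n-1$. The tori are $\pi_1$-injective because the chambers are. The component $N_\sigma$ is the Tomei manifold of the
  permutohedron $B_\sigma$. In \eqref{eq:reflection}, its fundamental group maps isomorphically onto $\Pi^0\cap\Pi_\sigma$, where
  $\Pi_\sigma=\langle s_\tau:\tau\subsetneq\sigma\rangle$. So $A$ is a block satisfying (1) and (3).

  The groups of the boundary tori normally generate $\pi_1\widehat A$ in $\pi_1A$. For (2), it remains to show that the normal
  closure $K$ of the groups $\Pi^0\cap\Pi_\sigma$ in $\Pi^0$ is all of $\Pi^0$. As $\Pi_\sigma$ maps onto $\Pi/\Pi^0$, the group $K$
  is normal in $\Pi$. In $\Pi/K$ we have $s_\tau=s_{\tau'}$ whenever $\tau$ and $\tau'$ are faces of equal dimension of one top
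  simplex. Any two top simplices of $L$ are joined by a chain of adjacent ones, and adjacent top simplices share faces of all
  dimensions up to $n-2$. So the image of $s_\tau$ depends only on $\dim\tau$. As in lemma \ref{lem:tomei}, it follows that
  $K=\Pi^0$.
\end{proof}

\subsection{Closing up}

The last step uses a graph manifold of the kind studied in \cite{FLS}.

\begin{lem}\label{lem:closing}
  For $q\geq 1$ and $n\geq 4$ there is a block $P$, glued from blocks $P_1,\ldots,P_q$, whose boundary consists of $q$ tori and
  which has the following property. Killing a coordinate circle of the first boundary torus kills the images of all the groups
  $\pi_1P_i$ in $\pi_1P$.
\end{lem}
\begin{proof}
  Let $P_i=S\times T^{n-2}$, where $S$ is a $2$-sphere with $2n-3$ open disks removed. The fundamental group of each boundary torus
  has a basis $(c,e_1,\ldots,e_{n-2})$, where $c$ is a boundary curve of $S$ and the $e_j$ come from the fibre $T^{n-2}$. Leave one
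  boundary torus of each $P_i$ free. Glue the other $2n-4$ by linear maps which permute these bases up to sign, with signs chosen
  to reverse the orientation:
  \begin{itemize}
    \item Glue one torus of $P_i$ to one torus of $P_{i+1}$, with indices modulo $q$, by the transposition of $c$ and $e_2$.
    \item For each $j=2,\ldots,n-2$, glue two tori of $P_i$ to each other by the cycle $e_1\mapsto e_j\mapsto c\mapsto e_1$.
  \end{itemize}
  Now kill $e_1$ in $P_1$. The gluings of the first kind show that $e_1$ is killed in every $P_i$. Those of the second kind show
  that all the $e_j$ are killed. On both sides of every gluing, $c$ is identified with a fibre class of the other side. So all
  boundary curves of $S$ but one are killed, and these normally generate $\pi_1S$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:topological}]
  Start with the disjoint union of the block $A$ from proposition \ref{prop:block} and its mirror image $-A$. By lemma
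  \ref{lem:tomei}, the boundary components which are not tori come in pairs $(N,-N)$ with $N\in\mathcal C_h$ for some $h$.

  Take such a pair, with $h\geq 1$ minimal for $N$. Choose walls $\Sigma_1,\ldots,\Sigma_k\in\mathcal C_{h-1}$ whose groups normally
  generate $\pi_1N$. Apply lemma \ref{lem:drilling} to the list $\Sigma_1,\Sigma_1,\ldots,\Sigma_k,\Sigma_k$, and glue the ends of
  the resulting block $C$ to $N$ and $-N$. The new boundary components are two copies of each
  $\Sigma_i\times S^1\in\mathcal C_{h-1}$. They again form pairs, because $\Sigma_i\times S^1$ has an orientation-reversing
  diffeomorphism. Repeat this step until all boundary components are tori. The process terminates, since each step replaces a pair
  in $\mathcal C_h$ by finitely many pairs in $\mathcal C_{h-1}$.

  Let $q$ be the number of tori which remain, and glue the block $P$ of lemma \ref{lem:closing} to them. In doing so, identify the
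  circle in proposition \ref{prop:block}(3) with the distinguished circle of $P$. The result $M$ is a closed block with
  $G\subset\pi_1M$, and it contains $\pi_1$-injective tori along which we glued.

  Say that a connected subspace of $M$ \emph{dies} if its fundamental group has trivial image in $\pi_1M/\ncl{g}$. By lemma
  \ref{lem:closing}, all the $P_i$ die, and so do the $q$ tori. Now go through the blocks $C$ in the reverse order of their
  construction. Each inner component of $C$ is one of the $q$ tori or an end of a block constructed later, so it dies. By lemma
  \ref{lem:drilling}, $C$ dies, and so do its ends. Finally, all boundary components of $A$ and $-A$ die, so these two blocks die by
  proposition \ref{prop:block}(2).

  Thus $M$ is a graph of spaces all of whose vertex spaces die, and $g$ lies in a vertex group. Hence $\pi_1M/\ncl{g}$ is the
  fundamental group of the underlying graph.
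\end{proof}

\section{Manifolds of finite K-area}

\label{sec:finite}

We can now prove the remaining results of the introduction. We first note that a closed oriented $n$-manifold $M$ with $n\geq 2$
has finite K-area if $F=(\pi_1M)_\MF$ is free. For even $n$, this follows from theorem \ref{thm:invariance}(1) and (H4), since
$H_n(F;\Q)=0$. For odd $n$, lemma \ref{lem:radical} gives $(\pi_1M\times\Z)_\MF=F\times\Z$, and $H_{n+1}(F\times\Z;\Q)=0$.

\begin{proof}[Proof of theorem \ref{thm:aspherical}]
  Apply theorem \ref{thm:topological} to the group $G$ and the element $w$ of theorem \ref{thm:group}, with $d=3$. By lemma
  \ref{lem:radical}, $w\in\Rad\pi_1M$. The quotient $\pi_1M/\ncl{w}$ is free, hence MF, so it equals $(\pi_1M)_\MF$. For a finite
  connected cover $M'$, the same lemma shows that $(\pi_1M')_\MF$ is a subgroup of this free group. Now (1) follows from
  proposition \ref{prop:trivial}, (H4) and the observation above.

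  For (2), take a collar $T^{n-1}\times[0,1]$ of a $\pi_1$-injective torus in $M$. A component of its preimage in the universal
  cover is $\R^{n-1}\times[0,1]$, with a metric which is bi-Lipschitz to the Euclidean one. Fix a smooth map
  $h\colon\R^{n-1}\times[0,1]\to S^n$ of degree one which is constant outside a compact subset of the interior. The map
  $(x,s)\mapsto h(\lambda x,s)$ multiplies areas by $O(\lambda)$ as $\lambda\to 0$, and it extends by a constant to the universal
  cover.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:essential}]
  Essential manifolds of dimension at most three are compactly enlargeable; for dimension three see \cite{KN}. So are their
  products with $S^1$. Hence they have infinite K-area \cite{Gro}.

  For $n\geq 2$, let $X_n$ consist of the torus $T^n$, of $n$ copies of the finite classifying space of $G$, and of $n$ cylinders.
  The $i$-th cylinder joins the $i$-th coordinate circle to a loop representing $w$ in the $i$-th copy. Then $X_n$ is a finite
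  aspherical complex. By the Mayer--Vietoris sequence, $[T^n]\neq 0$ in $H_n(X_n;\Q)$. Killing the $n$ copies of $w$ leaves a free
  group, which is therefore $(\pi_1X_n)_\MF$.

  Now let $n\geq 4$. Take connected sums of $T^n$ with copies of $S^1\times S^{n-1}$ to make the map to $X_n$ surjective on
  fundamental groups. Then kill the kernel by finitely many surgeries along circles. This gives a closed oriented manifold $M$ and
  a map $M\to X_n$ which is an isomorphism on fundamental groups and sends $[M]$ to $[T^n]$. So $M$ is essential and has finite
  K-area.
\end{proof}

The complex $X_2$ shows that a non-zero rational class of degree two in the homology of a group need not have infinite K-area. With
Hilbert module bundles in place of bundles of finite rank, such classes are always detected, by the construction of Hanke and
Schick \cite{HS08}.

Finally, consider aspherical manifolds of dimensions $4$ and $5$. If some non-MF group has a finite two-dimensional classifying
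space, then theorem \ref{thm:topological}, applied to a non-trivial element of its radical, extends theorem \ref{thm:aspherical} to
all $n\geq 4$. Two-dimensional groups which are not sofic have recently been found \cite{ST}, but we do not know whether they are
MF. Conversely, by theorem \ref{thm:invariance}(2), the fundamental group of a closed aspherical $4$-manifold of finite K-area
either is not MF or has no $\gamma$-element.

\appendix

\section{A Kazhdan group with a proper self-embedding}

\label{app:kazhdan}

Here we prove proposition \ref{prop:kazhdan}. Let $\Theta$ be a graph immersed in the wedge $B$ of two circles $a$ and $b$. It
presents the group $\langle a,b\mid\Theta\rangle$, whose relators are the labels of its closed paths. A \emph{piece} is an immersed
path in $B$ which lifts to $\Theta$ in more than one way. The graph satisfies $Gr'(\alpha)$ if every piece contained in a cycle $C$
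has length less than $\alpha|C|$. For $\alpha\leq\frac 16$ and a disjoint union of finite graphs, this has the following
consequences; see \cite{Oll} and \cite[section 2]{Gru}.
\begin{itemize}
  \item[(S1)] Attaching disks to $B$ along free bases of the fundamental groups of the components gives an aspherical complex.
  \item[(S2)] Every non-empty reduced word which is trivial in the group has a subword labelling more than half of a simple cycle
    of the graph (Greendlinger's lemma).
\end{itemize}

By \cite[proposition 7.1]{OW}, there is a finite graph $\Theta_0$ of girth greater than $100$ which satisfies
$Gr'(\frac 1{100})$ and presents a group with property (T). No cycle of $\Theta_0$ is labelled by a power of a letter. So we can
choose $m\geq 2$ greater than the length of every path in $\Theta_0$ which is labelled by such a power. Let $\theta$ be the
substitution $a\mapsto a^m$, $b\mapsto b^m$. Let $\Theta_{i+1}=\theta(\Theta_i)$ be obtained from $\Theta_i$ by subdividing every
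edge into $m$ edges with the same label. By \cite[lemma 6.4]{OW}, the graph $\Theta=\bigsqcup_{i\geq 0}\Theta_i$ satisfies
$Gr'(\frac 8{100})$.

\begin{proof}[Proof of proposition \ref{prop:kazhdan}]
  Let $f\colon B\to B$ wrap each circle $m$ times around itself. Let $c$ run through the loops in $B$ given by free bases of the
  fundamental groups of the components of $\Theta_0$. Attach a cell $d_{i,c}$ along $f^i\circ c$ for every $i\geq 0$. The resulting
  complex $Y$ is aspherical by (S1), and $f$ extends to $Y$ as required in (1). The group $H=\langle a,b\mid\Theta\rangle$ has
  property (T), being a quotient of $\langle a,b\mid\Theta_0\rangle$. By (S2), $a$ and $b$ are non-trivial. This proves (2).

  Suppose that $\theta\colon H\to H$ is not injective, and let $v$ be a shortest word representing a non-trivial element of its
  kernel. The word $\theta(v)$ is reduced. By (S2), it has a subword $s$ labelling more than half of a simple cycle
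  $C\subset\Theta_i$. A subpath of $C$ labelled by the $k$-th power of a letter contains a piece of length $k-1$, so
  $k<\frac 8{100}|C|+1<\frac 9{100}|C|$. Hence $s$ has at least three syllables, and so contains a complete syllable of $\theta(v)$.
  This has length at least $m$, so $i\geq 1$ by the choice of $m$.

  Along $C$, the letter changes only at vertices of $\Theta_{i-1}$. In $\theta(v)$, it changes only between the blocks $a^{\pm m}$
  and $b^{\pm m}$ which come from the letters of $v$. Since the letter does change in $s$, these blocks are aligned with the
  subdivided edges of $\Theta_{i-1}$. Complete the two partial blocks at the ends of $s$. We obtain a subword of $v$ which runs
  along more than half of the cycle of $\Theta_{i-1}$ corresponding to $C$. So $v$ can be shortened, a contradiction.

  Finally, $H_2(Y;\Z)\neq 0$, because $Y$ has infinitely many $2$-cells and only two edges. The image of $f_*^k$ on this group
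  consists of cycles supported on the cells $d_{i,c}$ with $i\geq k$. These images have trivial intersection, so $f_*$ is not
  surjective on $H_2(Y;\Z)$. As $Y$ is aspherical, $\theta$ is not an automorphism. This proves (3).
\end{proof}

\end{document}
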